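\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\SSS}{\mathbb S}
\newcommand{\GG}{{\cal G}_\theta}
\newcommand{\conv}{{\rm conv}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbx}{\hfill\rule{.46em}{.46em}\medskip}
\newcommand{\pf}[1]{\vskip 1mm\noindent{\bf #1. }}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{pr}[theo]{Proposition}

\begin{document}
\title{Sharp stability for volumes of polar bodies\\ along shadow systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Meyer and Reisner, $|K_t^*|^{-1}$ is convex along every shadow
system of convex bodies $K_t\subset\R^d$, the polars being taken at the Santal\'o
points. We strengthen this inequality by a remainder term, quadratic in the
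distance between the affine classes of the bodies, with the explicit constant
$10^{-6}d^{-4}$. For $d\geq 3$ we show that the exponent 2 is optimal. It follows
that $|K_t^*|^{-1}$ is affine only for affine motions, which solves a problem of
Meyer and Reisner.

As an application we find, in every dimension, the exact order of stability of
the Blaschke-Santal\'o inequality in the Banach-Mazur distance.
\end{abstract}

\section{Introduction and notations}

Let $d\geq 2$ and let $K$ be a {\em convex body\/} in $\R^d$, with volume $|K|$
and support function $h_K$. When $0$ is interior to $K$, its {\em polar\/} is
$K^\circ=\{\xi\,;\,h_K(\xi)\leq 1\}$. The {\em Santal\'o point\/} $S(K)$ is the
interior point $z$ that minimizes $|(K-z)^\circ|$. It is also the only one for
which $(K-z)^\circ$ has its centroid at $0$. We write $K^*=(K-S(K))^\circ$. The
{\em volume product\/} $\Pi_d(K)=|K||K^*|$ is affinely invariant.

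Given a unit vector $\theta$, a bounded set $M\subset\R^d$ and a bounded function
$\psi$ on $M$, the closed convex hulls
\[K_t=\conv\{x+t\psi(x)\theta\,;\,x\in M\}\,,\qquad t\in[a,b]\,,\]
form a {\em shadow system\/} along $\theta$. It is called {\em non-degenerate\/}
when every $K_t$ is a convex body. The notion goes back to Rogers and Shephard
\cite{RS}, as does the convexity of $t\mapsto|K_t|$.

The convexity of $t\mapsto|K_t^*|^{-1}$ was discovered by Campi and Gronchi
\cite{CG} for symmetric bodies and established in general by Meyer and Reisner
\cite{MR}. In the symmetric case it was extended to other measures in
\cite{CFPP}. Meyer and Reisner also showed: {\em if $|K_t^*|^{-1}$ and $|K_t|$ are
both affine in $t$, then the bodies $K_t$ are affinely equivalent.} They asked, in
the Problem that follows their Proposition~7, whether the hypothesis on $|K_t|$
can be weakened. Their argument was later extended by Milman and Yehudayoff
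\cite{MY}, in connection with affine quermassintegrals (see the survey
\cite[\S 1.2]{FMZ}), but we know of no answer to that question and of no
quantitative form of their theorem. The main application in \cite{MR} was Mahler's
conjecture for polytopes with at most $d+3$ vertices. Since then Chen, Li, Xi and
Xu \cite{CLXX} have used shadow systems to prove the conjecture in $\R^3$, and a
proof in all dimensions has been announced in \cite{OAI}. We do not use these
results.

In Section~2 we prove the convexity inequality with a quadratic remainder
(Theorem~\ref{th-A}). No symmetry, no smoothness and no hypothesis on $|K_t|$ is
needed. We deduce that the hypothesis on $|K_t|$ in the case of equality can be
dropped altogether (Corollary~\ref{cor-A}). An example then shows that the
exponent is optimal for $d\geq3$, and that the constant must decay at least like
$1/d$ (Proposition~\ref{pr-B}).

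The proof does not use the theorem of \cite{MR}. As in \cite{CG}, we write
$|K^*|$ as an integral of $h_K^{-d}$ over hyperplanes. We then bound the tangents
of $t\mapsto|K_t^*|^{-1}$ by mass transportation. Inequalities of such ``above
tangent'' type, for functions on a single Euclidean space and without remainder,
are due to Cordero-Erausquin and Klartag \cite{CK} and to Klartag \cite{Kl}; see
also \cite{HS}. The use of the arithmetic-geometric mean inequality with an
integration by parts is Gromov's method, in the form of \cite{CNV}. Extracting a
remainder from it is the idea of Figalli, Maggi and Pratelli \cite{FMP}. What is
particular to our problem is that two transport maps are needed, and that the
centroid property of the Santal\'o point lets one affine map normalize both.
Since the proof in \cite{CG} rests on the Borell-Brascamp-Lieb inequality, the
sharp stability theorem for that inequality, by Figalli, van Hintum and Tiba
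\cite{FHT}, is also closely related and suggests another route to a quadratic
remainder. The direct route taken here gives a constant that is polynomial in
$1/d$.

In Section~3 we turn to the Blaschke-Santal\'o inequality
$\Pi_d(K)\leq\Pi_d(B)$, where $B$ is the Euclidean unit ball. Suppose that
$\Pi_d(K)=(1-\eps)\Pi_d(B)$. B\"or\"oczky \cite{Bo} bounded the logarithm of the
Banach-Mazur distance $d_{BM}(K,B)$ by a power of $\eps$. Ball and B\"or\"oczky
\cite{BB} reached the exponent $\frac1{3(d+1)}$, up to a logarithm, and noted that
it cannot exceed $\frac2{d+1}$. For the plane see \cite{Iv}. Recently
B\"or\"oczky, Patsalos and Saroglou \cite{BPS} proved stability for the volume of
the symmetric difference, and improved the estimate of \cite{BB} as a consequence.
However, a bound of the best possible order $\sqrt\eps$ on that volume yields by
itself only the exponent $\frac1{d+1}$. We obtain the exact order
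(Theorem~\ref{th-B}). It is $\eps^{2/(d+1)}$ for $d\geq4$,
$\sqrt{\eps\log(1/\eps)}$ for $d=3$ and $\sqrt\eps$ for $d=2$.

We now fix the remaining notations, and refer to \cite{Sch} for general facts on
convex bodies. For convex bodies $E,F$ let
\[\tau(E,F)=1-\frac{|E\cap F|}{\max(|E|,|F|)}=
\frac{\max(|E\setminus F|,|F\setminus E|)}{\max(|E|,|F|)}\,.\]
This is the total variation distance between the uniform probabilities on $E$ and
on $F$. Thus it is an affinely invariant metric, bounded by 1. Let $\GG$ be the
group of the maps $x\mapsto x+\ell(x)\theta$, with $\ell$ an affine function, that
have positive determinant. We set
\[\delta_\theta(K,L)=\inf_{A\in\GG}\tau\big(K^*,(AL)^*\big)\,.\]
Since $\GG$ is a group, $\delta_\theta$ is symmetric and satisfies the triangle
inequality.

A convex body $E$ is {\em isotropic\/} if the uniform probability on $E$ has mean
$0$ and identity covariance. Every convex body has an isotropic affine image. If
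$E$ is isotropic and $\theta$ is a unit vector, then
\begin{equation}\label{iso}
B\subset E\subset(d+1)B\qquad\mbox{and}\qquad
\frac1{|E|}\int_E|\langle\xi,\theta\rangle|\,d\xi\geq\frac14\,.
\end{equation}
The inclusions follow from \cite[Theorem 4.1]{KLS}. The inequality holds because a
log-concave density on $\R$ with variance 1 is bounded by 1 \cite[Lemma 5.5]{LV}.
Finally, $v'$ is the Jacobian matrix of a map $v$, and $\|v'\|$ is its
Hilbert-Schmidt norm.

\section{The strong convexity of $t\mapsto|K_t^*|^{-1}$}

\begin{theo}\label{th-A}
Let $K_t$, $t\in[a,b]$, be a non-degenerate shadow system along $\theta$ in
$\R^d$, and let $\gamma_d=10^{-6}d^{-4}$. If $s,t\in[a,b]$, $0<\lambda<1$ and
$u=(1-\lambda)s+\lambda t$, then
\begin{equation}\label{main}
\frac1{|K_u^*|}\leq
(1-\lambda)\,\frac{1-\gamma_d\,\delta_\theta(K_u,K_s)^2}{|K_s^*|}
+\lambda\,\frac{1-\gamma_d\,\delta_\theta(K_u,K_t)^2}{|K_t^*|}\,.
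\end{equation}
\end{theo}

Theorem~1 of \cite{MR} is (\ref{main}) with $0$ in place of $\gamma_d$.

Our first lemma is a weighted Cheeger inequality of the kind found by Bobkov and
Ledoux \cite{BL}. We include a proof, along their lines, to have explicit
constants. Here and in Lemma~\ref{lem-B} we use the cut-off functions
$\chi_j(Y)=\min(1,(2-|Y|/j)_+)$. They increase to 1, and $\nabla\chi_j$ has length
at most $1/j$ and vanishes outside $\{j\leq|Y|\leq2j\}$.

\begin{lem}\label{lem-A}
Let $\nu$ be a probability on $\R^n$ with density $\varphi^{-n-2}$, where
$\varphi$ is positive and convex, and assume that $\nu\{|Y|\leq R\}\geq\frac34$.
If $v:\R^n\to\R^n$ is $C^1$ and $\nu$-integrable, with $\int v\,d\nu=0$, then
\[\int|v|\,d\nu\leq8\int(R+|Y|)\,\|v'\|\,d\nu\,.\]
\end{lem}

\pf{Proof} By Borell's theorem \cite{Bor}, for Borel sets $E,F$ of positive
measure and $0<s<1$,
\[\nu\big((1-s)E+sF\big)^{-1/2}\leq(1-s)\nu(E)^{-1/2}+s\,\nu(F)^{-1/2}\,.\]
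Let $g\geq0$ be Lipschitz and compactly supported, with $\nu\{g>0\}\leq\frac12$.
For $0<s<\frac12$ put $g_s(Y)=\max_{|Z|\leq R}g\big(\frac{Y-sZ}{1-s}\big)$. For
$c>0$ we have $\{g_s>c\}=(1-s)\{g>c\}+s\{|Z|\leq R\}$, and therefore
\[\nu\{g_s>c\}\geq\Big(1-s+s\sqrt{2/3}\Big)^{-2}\nu\{g>c\}
\geq\Big(1+\frac s3\Big)\nu\{g>c\}\,.\]
Integration in $c$ gives $\int g\,d\nu\leq3\int\frac{g_s-g}s\,d\nu$. The
quotients $(g_s-g)/s$ are uniformly bounded. Their upper limit as $s\to0$ is at
most $(R+|Y|)|\nabla g|$ wherever $g$ is differentiable. Hence
\begin{equation}\label{cheeger}
\int g\,d\nu\leq3\int(R+|Y|)\,|\nabla g|\,d\nu\,.
\end{equation}
This extends to locally Lipschitz, integrable $g\geq0$ with
$\nu\{g>0\}\leq\frac12$. Indeed, we may apply it to $\chi_jg$, and for $j\geq R$
the additional term is at most $9\int_{|Y|\geq j}g\,d\nu$, which tends to $0$.

Now let $f$ be $C^1$ and integrable, with mean $0$ and median $m$. Then
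$|m|\leq\int|f-m|\,d\nu$. Applying (\ref{cheeger}) to the positive and negative
parts of $f-m$, we get
\[\int|f|\,d\nu\leq2\int|f-m|\,d\nu\leq6\int(R+|Y|)\,|\nabla f|\,d\nu\,.\]
Take $f=\langle v,Z\rangle$ and average over a standard Gaussian vector $Z$. The
average of $|f|$ is $\sqrt{2/\pi}\,|v|$, that of $|\nabla f|$ is at most $\|v'\|$,
and $6\sqrt{\pi/2}<8$. \bbx

In the rest of this section we write $\R^d=\R^{d-1}\times\R$, take $\theta=e_d$,
and let $P$ be the projection on the first factor. The elements of $\GG$ are the
maps
\[A(X,x)=(X,\alpha x+\langle V,X\rangle+\beta)\,,\qquad
\alpha>0,\quad V\in\R^{d-1},\quad\beta\in\R\,,\]
and for such a map
\begin{equation}\label{action}
(AL)^*=\{(Y,y)\,;\,(Y+yV,\alpha y)\in L^*\}\,,\qquad|(AL)^*|=|L^*|/\alpha\,.
\end{equation}
So $\tau(K^*,(AL)^*)$ is a continuous function of $(\alpha,V)$, which tends to 1
as $|\log\alpha|+|V|\to\infty$. In particular, the infimum that defines
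$\delta_\theta$ is attained.

Let $\Omega=\R^{d-1}\times\{-1,1\}$, with Lebesgue measure on each of its two
{\em sheets}. Its points are denoted by $\xi=(Y,y)$, and all derivatives on
$\Omega$ are taken in $Y$. Let $K$ be a convex body with $S(K)=0$ and let $h=h_K$.
If $F$ is continuous on $\R^d$ and positively homogeneous of degree $j\geq0$, then
\begin{equation}\label{polar}
\int_{K^*}F=\int_\Omega\int_0^{1/h(\xi)}F(r\xi)\,r^{d-1}\,dr\,d\xi
=\frac1{d+j}\int_\Omega F\,h^{-d-j}\,.
\end{equation}
In particular
\begin{equation}\label{center}
\int_\Omega h^{-d}=d\,|K^*|\qquad\mbox{and}\qquad
\int_\Omega\xi\,h(\xi)^{-d-1}\,d\xi=0\,.
\end{equation}
The second identity says that the two densities $h(\cdot,\pm1)^{-d-1}$ on
$\R^{d-1}$ have {\em equal masses and opposite barycenters}.

\begin{lem}\label{lem-B}
Let $F$ be a $C^1$ vector field on one sheet of $\Omega$, such that $\dv F\geq0$
and $\int|F|\,h^{-d-1}<\infty$. Then, on this sheet,
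\[\int h^{-d}\,\dv F=d\int\langle F,\nabla h\rangle\,h^{-d-1}<\infty\,.\]
\end{lem}

\pf{Proof} The field $\chi_jh^{-d}F$ is Lipschitz and compactly supported, so
\[\int\chi_jh^{-d}\,\dv F=d\int\chi_j\langle F,\nabla h\rangle h^{-d-1}
-\int\langle F,\nabla\chi_j\rangle h^{-d}\,.\]
As $h$ grows linearly, the last integral is bounded by a constant times
$\int_{|Y|\geq j}|F|h^{-d-1}$, and tends to $0$. The other two converge by
monotone and by dominated convergence, $\nabla h$ being bounded. \bbx

For a convex body $L$, $X\in PL$ and $y=\pm1$, put
\[w_L(X,y)=\max\{xy\,;\,(X,x)\in L\}\,.\]
This function is bounded and upper semicontinuous, and
\begin{equation}\label{young}
\langle X,Z\rangle+w_L(X,y)\leq h_L(Z,y)\qquad\mbox{for all }Z\in\R^{d-1}\,.
\end{equation}
Suppose that $\nabla h$ exists at $\xi=(Y,y)\in\Omega$, as it does almost
everywhere. If $(X,x)$ maximizes $\langle\cdot,\xi\rangle$ on $K$, then $X$ is a
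subgradient of $h(\cdot,y)$ at $Y$, so $X=\nabla h(\xi)$. Thus
$\nabla h(\xi)\in PK$ and
\begin{equation}\label{touch}
\langle\nabla h(\xi),Y\rangle+w_K(\nabla h(\xi),y)=h(\xi)\,.
\end{equation}
For every convex body $L$ with $PL=PK$ we may therefore define
\[N(K,L)=\int_\Omega w_L(\nabla h(\xi),y)\,h(\xi)^{-d-1}\,d\xi\,.\]
The Santal\'o point of $L$ is not required to be $0$.

\begin{lem}\label{lem-C}
We have $N(K,K)=|K^*|$, and $N(K,AL)=\alpha N(K,L)$ for every $A\in\GG$ with
determinant $\alpha$.
\end{lem}

\pf{Proof} By (\ref{touch}) and Lemma~\ref{lem-B} with $F(Y)=Y$,
\[N(K,K)=\Big(1-\frac{d-1}d\Big)\int_\Omega h^{-d}=|K^*|\,.\]
Next, $w_{AL}(X,y)=\alpha w_L(X,y)+y\langle V,X\rangle+y\beta$. The second term
contributes $0$ to $N(K,AL)$ by Lemma~\ref{lem-B} with $F\equiv V$. The third
contributes $0$ by (\ref{center}). \bbx

The following inequality is related to Theorem~\ref{th-A} as Minkowski's first
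inequality is related to the Brunn-Minkowski theorem.

\begin{pr}\label{pr-A}
Assume that $S(K)=0$ and that $K^*$ is isotropic. Then every convex body $L$ with
$PL=PK$ satisfies
\[N(K,L)\leq\frac{|K^*|^2}{|L^*|}\,\Big(1-\gamma_d\,\delta_\theta(K,L)^2\Big)\,.\]
\end{pr}

\pf{Proof} Put $D=1-N(K,L)|L^*|/|K^*|^2$. We must show that
$D\geq\gamma_d\delta_\theta(K,L)^2$.

\pf{Step 1. Normalization} By (\ref{action}) and Lemma~\ref{lem-C}, neither side
changes when $L$ is replaced by $AL$, $A\in\GG$. Let $k=h_{L-S(L)}$, so that
(\ref{center}) holds for $k$ and $L^*$. The replacement turns $k(Y,y)$ into
$\alpha k((Y+yV)/\alpha,y)$. It multiplies the mass of $k(\cdot,1)^{-d-1}$ by
$\alpha^{-2}$ and moves its barycenter from $Z$ to $\alpha Z-V$. So we may assume
that $k^{-d-1}$ and $h^{-d-1}$ have the same mass and the same barycenter on the
upper sheet. By (\ref{center}), the same is then true on the lower sheet.

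\pf{Step 2. Transportation} We use the following form of the theorems of Brenier,
McCann and Caffarelli (\cite[Theorem 1]{CF}; it is elementary for $n=1$). {\em If
$f,g$ are positive, locally Lipschitz functions on $\R^n$ with the same finite
integral, then there is a $C^1$ diffeomorphism $T$ of $\R^n$, the gradient of a
convex function, such that $f=(g\circ T)\det T'$.}

Let $T_y$ be this map for $f=h(\cdot,y)^{-d-1}$ and $g=k(\cdot,y)^{-d-1}$. For
$\xi=(Y,y)\in\Omega$ set
\[T\xi=(T_yY,y)\,,\qquad v(\xi)=T_yY-Y\,,\qquad G(\xi)=\frac{k(T\xi)}{h(\xi)}\,.\]
The matrix $T_y'$ is symmetric and positive definite, and $\det T_y'=G^{d+1}$. On
each sheet $\int|T_y|h^{-d-1}=\int|Y|k^{-d-1}<\infty$, and $\int v\,h^{-d-1}=0$ by
Step~1. Let $\sigma$ be the probability on $\Omega$ with density
$h^{-d}/(d|K^*|)$, and let $r=|L^*|/|K^*|$. Changing variables and using
(\ref{center}) for $k$, we find
\[\int G\,d\sigma=r\,,\qquad
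\int_\Omega(h_L\circ T)\,h^{-d-1}
=\int_\Omega\big(k+\langle S(L),\cdot\rangle\big)k^{-d-1}=d\,|L^*|\,.\]
Now (\ref{young}), with $X=\nabla h(\xi)$ and $Z=T_yY$, and Lemma~\ref{lem-B},
with $F=T_y$, give
\[N(K,L)\leq d\,|L^*|-\int_\Omega\langle T_y,\nabla h\rangle h^{-d-1}
=|K^*|\Big(dr-\int\tr T_y'\,d\sigma\Big)\,.\]
Put $\Gamma=\tr T_y'+2-(d+1)G$ and $\eta=\int\Gamma\,d\sigma$. Then
$\int\tr T_y'\,d\sigma=\eta-2+(d+1)r$, and the last inequality becomes
\begin{equation}\label{deficit}
D\geq(1-r)^2+r\eta\,.
\end{equation}

\pf{Step 3. Pointwise estimates} Let $\kappa_1,\ldots,\kappa_{d-1}$ be the
eigenvalues of $T_y'$, and let $\kappa_d=\kappa_{d+1}=1$. These $d+1$ numbers have
geometric mean $G$. Hence $\sum_i\sqrt{\kappa_i}\geq(d+1)\sqrt G$, and so
\[\sum_{i=1}^{d-1}(\sqrt{\kappa_i}-\sqrt G)^2+2(1-\sqrt G)^2
\leq\sum_{i=1}^{d+1}\kappa_i-(d+1)G=\Gamma\,.\]
In particular $\eta\geq0$ and $D\geq0$. By the triangle and Cauchy-Schwarz
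inequalities,
\[\sum_{i=1}^{d-1}(\sqrt{\kappa_i}-1)^2\leq\Big(1+\frac{d-1}2\Big)\Gamma
\leq d\,\Gamma\,.\]
Since $\kappa-1=2(\sqrt\kappa-1)+(\sqrt\kappa-1)^2$ and
$(1-G)_+\leq2|1-\sqrt G|$, we obtain
\begin{equation}\label{point}
\|v'\|\leq2\sqrt{d\,\Gamma}+d\,\Gamma\,,\qquad(1-G)_+\leq\sqrt{2\Gamma}\,.
\end{equation}

\pf{Step 4. The mean displacement} Here we use isotropy. By (\ref{polar}) and
(\ref{iso}),
\[\frac{\int_\Omega|Y|h^{-d-1}}{\int_\Omega h^{-d-1}}
=\frac{\int_{K^*}|Y|}{\int_{K^*}|y|}\leq4\sqrt d\,.\]
Each sheet carries half of the mass. So the probability $\nu_y$ with density
proportional to $h(\cdot,y)^{-d-1}$ satisfies $\int|Y|\,d\nu_y\leq8\sqrt d$. By
Markov's inequality, Lemma~\ref{lem-A} applies to $\nu_y$ and $v(\cdot,y)$, with
$n=d-1$ and $R=32\sqrt d$. Adding over the two sheets, we get
\[\int\frac{|v|}h\,d\sigma\leq8\int W\,\|v'\|\,d\sigma\,,\qquad\mbox{where}\quad
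W=\frac{R+|Y|}h\,.\]
Formula (\ref{polar}), with $F=y^2$ and $F=|Y|^2$, gives
\[\int h^{-2}\,d\sigma=\frac{d+2}d\leq2\,,\qquad
\int|Y|^2h^{-2}\,d\sigma=\frac{(d+2)(d-1)}d\leq2d\,.\]
Thus $\|W\|_{L^2(\sigma)}\leq33\sqrt{2d}\leq50\sqrt d$. Also
$h(\xi)\geq|\xi|/(d+1)$ by (\ref{iso}), so that
$W\leq(d+1)\sqrt{R^2+1}\leq50\,d^{3/2}$. Together with (\ref{point}), these bounds
yield
\begin{equation}\label{displ}
\int\frac{|v|}h\,d\sigma\leq800\,d\sqrt\eta+400\,d^{5/2}\eta\,.
\end{equation}

\pf{Step 5. Conclusion} Integrating along rays as in (\ref{polar}), and using the
convexity of $x\mapsto x^{-d}$, we have
\[|L^*\setminus K^*|=\frac1d\int_\Omega(k^{-d}-h^{-d})_+
\leq\int_\Omega(h-k)_+\,k^{-d-1}=\int_\Omega(h\circ T-Gh)_+\,h^{-d-1}\,.\]
As $B\subset K^*$, the function $h$ is 1-Lipschitz, and $h\circ T\leq h+|v|$. By
(\ref{point}) and (\ref{displ}),
\begin{equation}\label{last}
\frac{|L^*\setminus K^*|}{|K^*|}\leq d\int\Big((1-G)_++\frac{|v|}h\Big)d\sigma
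\leq d\sqrt{2\eta}+800\,d^2\sqrt\eta+400\,d^{7/2}\eta\,.
\end{equation}
If $D\geq\gamma_d$ there is nothing to prove, because $\delta_\theta\leq1$.
Otherwise $\sqrt D\leq10^{-3}d^{-2}$, and (\ref{deficit}) gives
$|1-r|\leq\sqrt D$ and $\eta\leq1.01\,D$. The right-hand side of (\ref{last}) is
then at most $(1+808+1)d^2\sqrt D$. Finally
$|K^*\setminus L^*|=|L^*\setminus K^*|+(1-r)|K^*|$, whence
\[\delta_\theta(K,L)\leq\tau(K^*,L^*)\leq811\,d^2\sqrt D\leq\sqrt{D/\gamma_d}\,.\]
This proves the proposition. \bbx

\pf{Proof of Theorem~\ref{th-A}} An invertible affine map sends a shadow system
along $\theta$ to a shadow system along the image direction, and conjugates the
corresponding groups. So the statement is affinely invariant. We may assume that
$S(K_u)=0$, that $K_u^*$ is isotropic and, after a rotation, that $\theta=e_d$.

Let $\widetilde K\subset\R^{d+1}$ be the closed convex hull of the graph of
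$\psi$. It is compact, and $K_t=\{(X,x+tz)\,;\,(X,x,z)\in\widetilde K\}$. Hence
$PK_t$ does not depend on $t$, and for fixed $X$ and $y$
\begin{equation}\label{wconv}
t\mapsto w_{K_t}(X,y)=\max\{(x+tz)y\,;\,(X,x,z)\in\widetilde K\}
\quad\mbox{is convex.}
\end{equation}
With Lemma~\ref{lem-C} this gives
\[|K_u^*|=N(K_u,K_u)\leq(1-\lambda)N(K_u,K_s)+\lambda N(K_u,K_t)\,.\]
It remains to apply Proposition~\ref{pr-A} to both terms and to divide by
$|K_u^*|^2$. \bbx

\subsection{The case of equality}

We can now solve the Problem of \cite{MR}.

\begin{cor}\label{cor-A}
For a non-degenerate shadow system $K_t$, $t\in[a,b]$, along $\theta$, these two
conditions are equivalent:
\begin{itemize}
\item[1)] $t\mapsto|K_t^*|^{-1}$ is affine on $[a,b]$.
\item[2)] There is an affine function $\ell$ on $\R^d$ such that $K_t=H_tK_a$ for
all $t\in[a,b]$, where $H_tx=x+(t-a)\ell(x)\theta$.
\end{itemize}
When they hold, $|K_t|$ is affine in $t$ and $\Pi_d(K_t)$ is constant.
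\end{cor}

\pf{Proof} Assume 2). The function $\det H_t$ is affine in $t$, equals 1 at $t=a$,
and does not vanish since the system is non-degenerate. So it is positive, and
\[|K_t^*|^{-1}=|K_a^*|^{-1}\det H_t\,,\qquad|K_t|=|K_a|\det H_t\,.\]
This gives 1) and the last assertion.

Assume 1). By (\ref{main}), $\delta_\theta(K_u,K_a)=\delta_\theta(K_u,K_b)=0$ for
$a<u<b$, and hence also $\delta_\theta(K_b,K_a)=0$. The infimum is attained, so
each $K_u$, $u\in[a,b]$, is a translate of $A_uK_a$ for some $A_u\in\GG$. The two
bodies have the same projection, so the translation is parallel to $\theta$. We
absorb it in $A_u$ and have $K_u=A_uK_a$.

Choose $\ell$ so that $H_b=A_b$. Then every $H_u$ is in $\GG$. The function
$u\mapsto w_{H_uK_a}(X,y)$ is affine, and agrees with $w_{K_u}(X,y)$ at $u=a$ and
at $u=b$. By (\ref{wconv}), $K_u\subset H_uK_a$. On the other hand
$\det A_u=|K_a^*|/|K_u^*|$ is affine in $u$, so it equals $\det H_u$. Thus $K_u$
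and $H_uK_a$ have the same volume, and they coincide. \bbx

\subsection{The size of the remainder}

\begin{pr}\label{pr-B}
Let $d\geq3$ and $\gamma,q>0$. Suppose that (\ref{main}) holds for all
non-degenerate shadow systems of symmetric polytopes in $\R^d$, with
$\gamma\delta_\theta^q$ in place of $\gamma_d\delta_\theta^2$. Then $q\geq2$, and
if $q=2$ then $\gamma\leq9/(d-2)$.
\end{pr}

\pf{Proof} Let $n=d-1$ and $m=\lfloor n/2\rfloor\geq n/3$. Take numbers
$s_1,\ldots,s_n$ of which $m$ equal $1$, $m$ equal $-1$, and the remaining one, if
any, equals $0$. Consider the shadow system
\[K_t=\conv\{\pm e_i\pm(1+ts_i)e_d\,;\,1\leq i\leq n\}\,,\qquad|t|\leq1/2\,,\]
where the signs are independent. For positive $c_1,\ldots,c_n$ with mean $\bar c$,
let $Q(c)=\{(Y,y)\,;\,|Y_i|+c_i|y|\leq1\mbox{ for all }i\}$. Then $K_t^*=Q(c)$ with
$c_i=1+ts_i$. By the arithmetic-geometric mean inequality,
\[|Q(c)|=2^d\int_0^\infty\prod_i(1-c_iy)_+\,dy\leq\frac{2^d}{d\,\bar c}
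=\frac{|K_0^*|}{\bar c}\,.\]
Pairing the factors and using $(1-x)_+^m\geq1-mx$, we also get
\begin{equation}\label{example}
|K_{-t}^*|=|K_t^*|\geq2^d\int_0^1\big((1-y)^n-mt^2y^2(1-y)^{n-2}\big)dy
\geq|K_0^*|\Big(1-\frac{t^2}{d-2}\Big)\,.
\end{equation}

Let $A\in\GG$. The horizontal sections of $K_0^*$ and of $(AK_t)^*$ are boxes with
parallel sides, and two such boxes overlap most when they are concentric. So
(\ref{action}) gives $|K_0^*\cap(AK_t)^*|\leq|Q(c)|$ with
$c_i=\max(1,\alpha(1+ts_i))$. For this choice
$\bar c\geq\min(1,\alpha)(1+|t|/3)$. By (\ref{example}), the larger of $|K_0^*|$
and $|(AK_t)^*|$ is at least $(1-t^2)|K_0^*|/\min(1,\alpha)$. Therefore
\[\delta_\theta(K_0,K_t)\geq1-\frac1{(1+|t|/3)(1-t^2)}=\frac{|t|}3+O(t^2)\,.\]
The assumed inequality for $K_{-t},K_0,K_t$, together with (\ref{example}), now
gives $\gamma\,(|t|/3+O(t^2))^q\leq t^2/(d-2)$. Let $t\to0$. \bbx

\noindent{\bf Problem. }The order of the best constant in (\ref{main}) lies between
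$d^{-4}$ and $d^{-1}$, and we have not determined it. Is it $d^{-1}$?

\section{Exact order of stability for Blaschke-Santal\'o inequality}

We now apply Theorem~\ref{th-A} to Steiner symmetrization. In this section $c$ and
$C$ are positive constants that depend only on $d$ and may change from line to
line, and $\mu$ is the uniform probability on $\SSS^{d-1}$. We put
$\eps(K)=1-\Pi_d(K)/\Pi_d(B)$ and
\[\omega_2(\eps)=\sqrt\eps\,,\qquad\omega_3(\eps)=\sqrt{\eps\log(e/\eps)}\,,\qquad
\omega_d(\eps)=\eps^{2/(d+1)}\quad(d\geq4)\,.\]
These functions increase on $[0,1]$, with $\omega_d(0)=0$.

\begin{theo}\label{th-B}
Every convex body $K$ in $\R^d$ satisfies
\[\log d_{BM}(K,B)\leq C\,\omega_d(\eps(K))\,.\]
There are symmetric bodies of revolution, with $\eps(K)>0$ arbitrarily small, for
which $\log d_{BM}(K,B)\geq c\,\omega_d(\eps(K))$.
\end{theo}

We first bound the symmetric difference between $K$ and a ball. Stability in this
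metric was obtained in \cite{BPS} by another method, and we claim no priority for
the next lemma. The passage to the exact order is made in Proposition~\ref{pr-C}.

\begin{lem}\label{lem-D}
Let $K$ be a dilate of an isotropic body, with $|K|=|B|$ and radial function
$\rho$. Then $\int|\rho-1|\,d\mu\leq C\sqrt{\eps(K)}$.
\end{lem}

\pf{Proof} Write $\eps=\eps(K)$. We claim that
\begin{equation}\label{refl}
\tau(K,UK)\leq C\sqrt\eps
\end{equation}
for every orthogonal reflection $U$ in a hyperplane $\theta^\perp$. To prove this
we may assume that $K$ is isotropic, that $\theta=e_d$, and that $\eps$ is small.

Let $L=K^\circ$. Then $S(L)=0$, $L^*=K$ and $\Pi_d(L)=|K||K^\circ|\geq\Pi_d(K)$.
There is a shadow system $L_t$, $t\in[-1,1]$, along $\theta$, of constant volume,
in which $L_1=L$, $L_{-1}=UL$, and $L_0$ is the Steiner symmetral of $L$ (see
\cite[Section 4]{MR}). By reflection,
$\delta_\theta(L_0,L_{-1})=\delta_\theta(L_0,L)$. Theorem~\ref{th-A} and the
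Blaschke-Santal\'o inequality for $L_0$ give
\[(1-\eps)\Pi_d(B)\leq\Pi_d(L)\leq
\big(1-\gamma_d\delta_\theta(L_0,L)^2\big)\Pi_d(B)\,.\]
So $\tau(K,E)\leq C\sqrt\eps$ for some $E=(AL_0)^*$, $A\in\GG$. Since $L_0^*$ is
invariant under $U$, (\ref{action}) shows that $E$ is invariant under $U\Sigma$,
where $\Sigma(Y,y)=(Y+2yV,y)$. It follows that $\tau(K,U\Sigma K)\leq C\sqrt\eps$.

If $V\neq0$, consider the function $y\langle Y,V\rangle/|V|$. By isotropy its mean
is $0$ on $K$ and $-2|V|$ on $U\Sigma K$. By (\ref{iso}) it is bounded by
$C(1+|V|)$ on both bodies. Hence $|V|\leq C\sqrt\eps\,(1+|V|)$ and, $\eps$ being
small, $|V|\leq C\sqrt\eps$. Now (\ref{iso}) gives
$\Sigma K\subset(1+C\sqrt\eps)K$, so
$\tau(U\Sigma K,UK)=\tau(\Sigma K,K)\leq C\sqrt\eps$. This proves (\ref{refl}).

An orthogonal map is a product of at most $d$ reflections, so (\ref{refl}) holds
for all $U\in O(d)$. Return to the normalization $\int\rho^d\,d\mu=1$. Then
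\[2\tau(K,UK)=\int|\rho(x)^d-\rho(U^{-1}x)^d|\,d\mu(x)\,.\]
Averaging over $U$ we get $\int|\rho^d-1|\,d\mu\leq C\sqrt\eps$, and
$|\rho-1|\leq|\rho^d-1|$. \bbx

Denote the surface area of $K$ by $|\partial K|$, and its {\em isoperimetric
deficit\/} by
\[I(K)=\frac{|\partial K|}{|\partial B|}\Big(\frac{|B|}{|K|}\Big)^{\frac{d-1}d}-1\,.\]

\begin{pr}\label{pr-C}
For every convex body $K$ in $\R^d$,
\[c\,\inf_AI(AK)\leq\eps(K)\leq d(d-1)\inf_AI(AK)\,,\]
where $A$ runs over all invertible affine maps.
\end{pr}

\pf{Proof} Assume that $|K|=|B|$, and let $v_j=V(K[j],B[d-j])/|B|$ be the
normalized mixed volumes. Then $v_0=v_d=1$, $v_1=\int h_K\,d\mu$ and
$v_{d-1}=1+I(K)$. By the Alexandrov-Fenchel inequalities the sequence $(v_j)$ is
log-concave, so
\begin{equation}\label{AF}
v_1\leq v_{d-1}^{\,d-1}\qquad\mbox{and}\qquad v_{d-1}\leq v_1^{\,d-1}\,.
\end{equation}
If $S(K)=0$, Jensen's inequality gives
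\[1-\eps(K)=\int h_K^{-d}\,d\mu\geq v_1^{-d}\geq(1+I(K))^{-d(d-1)}
\geq1-d(d-1)I(K)\,.\]
Since $\eps(K)$ is affinely invariant, the upper bound follows.

For the lower bound, place $K$ as in Lemma~\ref{lem-D}. By (\ref{iso}),
$\frac1{d+1}B\subset K\subset(d+1)B$. Thus $c\leq\rho\leq h_K\leq C$, and $\rho$
is Lipschitz on the sphere with $|\nabla\rho|\leq C$. Let
$J=\int|\nabla\rho|^2\,d\mu$. The formula
$v_{d-1}=\int\rho^{d-2}\sqrt{\rho^2+|\nabla\rho|^2}\,d\mu$ shows that
\[\int\rho^{d-1}\,d\mu+cJ\leq v_{d-1}\leq\int\rho^{d-1}\,d\mu+CJ\,.\]
As $\int\rho^{d-1}\,d\mu\leq1$, the right-hand inequality gives
\begin{equation}\label{IJ}
I(K)\leq CJ\,.
\end{equation}
The left-hand one, with (\ref{AF}) and Jensen's inequality, gives
$(\int h_K\,d\mu)^{d-1}\geq(\int\rho\,d\mu)^{d-1}+cJ$. Hence
$\int(h_K-\rho)\,d\mu\geq cJ$. Moreover $\rho^{-d}\leq2-\rho^d+C(\rho-1)^2$. Since
$|K^*|\leq|K^\circ|$, we obtain
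\[1-\eps(K)\leq\int h_K^{-d}\,d\mu\leq\int\rho^{-d}\,d\mu-c\int(h_K-\rho)\,d\mu
\leq1+C\|\rho-1\|_2^2-cJ\,,\]
that is, $J\leq C\eps(K)+C\|\rho-1\|_2^2$.

Expand $\rho-1$ in spherical harmonics. The part of degree greater than $m$ has
squared $L^2$ norm at most $J/m^2$. The projection on the degrees at most $m$ has a
bounded kernel, so it is bounded from $L^1$ to $L^2$. Therefore
\[\|\rho-1\|_2^2\leq J/m^2+C_m\|\rho-1\|_1^2\,,\]
where $C_m$ depends on $m$ and $d$. Choosing $m$ large, in terms of $d$ only, and
using Lemma~\ref{lem-D}, we get $J\leq C\eps(K)$. By (\ref{IJ}),
$I(K)\leq C\eps(K)$. \bbx

\pf{Proof of Theorem~\ref{th-B}} We use a theorem of Fuglede \cite{Fu}, due to
Bonnesen for $d=2$: {\em if $K$ is a convex body with $|K|=|B|$ and $I(K)\leq c$,
then a translate of $K$ contains $(1-\kappa)B$ and is contained in $(1+\kappa)B$,
where $\kappa=C\omega_d(I(K))$.} With Proposition~\ref{pr-C}, this gives the
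inequality when $\eps(K)$ is small. In the remaining range it follows from John's
bound $d_{BM}(K,B)\leq d$.

To construct the examples, let $s>0$ be small and put
\[f(\phi)=\int_\phi^{\pi/4}\min(r,s^{d-1}r^{2-d})\,dr\quad\mbox{for }
0\leq\phi\leq\frac\pi4\,,\qquad f(\phi)=0\quad\mbox{for }
\frac\pi4\leq\phi\leq\frac\pi2\,.\]
Let $p(x)=|x|(1+f(\phi))$, where $\phi$ is the angle between $x$ and the line
$\R e_d$. The even, $\pi$-periodic extension of $f$ satisfies $f\geq0$, and
$f''\geq-1$ in the sense of distributions. So $(1+f)''+(1+f)\geq0$, and the
restriction of $p$ to the span of $e_1$ and $e_d$ is an unconditional norm. Such a
norm is monotone in the absolute values of the coordinates, and hence $p$ is a norm
on $\R^d$. Let $K$ be its unit ball.

As $s\to0$, the two quantities $f(0)$ and
$\int_0^{\pi/4}f'(\phi)^2\phi^{d-2}\,d\phi$ are respectively of the orders
\[s,\ s^2\quad(d=2)\,;\qquad s^2\log\frac1s\,,\ s^4\log\frac1s\quad(d=3)\,;\qquad
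s^2,\ s^{d+1}\quad(d\geq4)\,.\]
The radial function of $K$ is $1/(1+f)$, and the proof of (\ref{IJ}) uses only
that $c\leq\rho\leq C$. By (\ref{IJ}), applied after a dilation, and by
Proposition~\ref{pr-C}, $\eps(K)$ is at most $C$ times the second quantity. In all
three cases, then, $\eps(K)\to0$ and $\omega_d(\eps(K))\leq Cf(0)$.

Let $\Lambda=d_{BM}(K,B)$. As $K$ is symmetric, there is a quadratic form $Q$ with
$p^2\leq Q\leq\Lambda^2p^2$. In the canonical basis we find $\tr Q\geq d+2f(0)$. On
the orthonormal basis $(e_1\pm e_d)/\sqrt2,e_2,\ldots,e_{d-1}$ we have $p=1$, so
$\tr Q\leq d\Lambda^2$. Hence
\[\log\Lambda\geq cf(0)\geq c\,\omega_d(\eps(K))\,.\]
Finally $\Lambda>1$, so $\eps(K)>0$ by the first part of the theorem. \bbx

\end{document}
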